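\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\Pp}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\T}{{\cal T}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\bf 1}}

\begin{document}

\title{\bf Dynamic Universality of \\ Two-Dimensional Critical Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We let critical site percolation on the triangular lattice evolve under an
arbitrary periodic, finite-range Markov dynamics that preserves its law.
The dynamics may conserve particles, and it need not be reversible or ergodic.
We prove that, unless no move can ever alter a connection, the macroscopic
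crossing events converge in finite-dimensional distributions to a single
process: continuum dynamical percolation, run at a constant speed.
We also find the Hausdorff dimension of the exceptional times for any prescribed
numbers of arms of the two colors. For an infinite cluster it is always $31/36$.
In particular, critical percolation is noise sensitive, and has exceptional
times, under the nearest-neighbor exclusion process. This settles questions of
Broman, Garban and Steif and of Garban and Vanneuville.
Exceptional times under exclusion are shown to exist on the square lattice as well.
\end{abstract}

\section{Introduction and Motivation}

Seen from far away, a system at a continuous phase transition is expected to
forget most of its microscopic definition. For equilibrium quantities very
little is remembered. Quantities that involve time usually remember more.
In the classification of Hohenberg and Halperin~\cite{hh}, one equilibrium
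critical point splits into several dynamic universality classes, and a
conservation law is normally enough to pass from one class to another.
The critical Ising model, for instance, is predicted to relax with different
exponents under spin flips and under spin exchanges. One would like to have a
nontrivial critical model for which all local dynamics can be classified rigorously.

Planar percolation is a natural candidate, because its equilibrium scaling limit
is known. Building on Schramm's $SLE$ and on Smirnov's proof of Cardy's
formula~\cite{smirnov}, Camia and Newman~\cite{cn} showed that the set of all
cluster boundaries on the triangular lattice converges to a conformally invariant
process of loops, now called $CLE_6$. This picture has since been extended to
near-critical loops~\cite{yao} and to the intrinsic metric~\cite{dmmy}, and a
recent preprint~\cite{openai} obtains the same limit on the square lattice.

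The time evolution is well understood for one dynamics, in which every site is
resampled independently of all the others. It was introduced by H\"aggstr\"om,
Peres and Steif~\cite{hps}. Benjamini, Kalai and Schramm~\cite{bks} proved that
crossing events are sensitive to such noise, and Schramm and Steif~\cite{ss}
proved that there are exceptional times at which an infinite cluster appears.
Garban, Pete and Schramm~\cite{gps10} found the sharp decorrelation time and
showed that these times form a set of dimension $31/36$. Tassion and
Vanneuville~\cite{tv} gave a second proof of the sharp decorrelation and obtained
the dimension $2/3$ for the times with infinite clusters of both colors.
A dynamical version of the full scaling limit was proposed by Camia, Fontes and
Newman~\cite{cfn} and constructed by Garban, Pete and Schramm~\cite{gps13,gps18}.

These works depend on the independence of the updates, and much less has been known
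without it. The basic test case is the exclusion process, in which sites exchange
their colors. Broman, Garban and Steif~\cite{bgs} proved noise sensitivity when
the range of the exchanges grows with the size of the system, and asked about
exchanges between nearest neighbors. Garban and Vanneuville~\cite{gv} proved that
exceptional times exist for very heavy-tailed exchange kernels, of order
$|x-y|^{-2-a}$ with $a<217/816$. They too left the nearest-neighbor case open.
The difficulty is that exclusion moves the Fourier spectrum of an event around
instead of damping it, and that it has arbitrarily slow modes.

In this paper we treat all local dynamics at once, and find only two
possibilities. Either no move can change which sites are connected, and then
nothing happens at large scales, or the dynamics belongs to the universality
class of independent updates. In the second case it has the same scaling limit up to a
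linear time change, the same decorrelation time, and the same dimensions of
exceptional times. Conservation laws, irreversibility and kinetic constraints
affect only the speed. Informally, loops of size $n$ are rearranged in a time of
order $n^{-3/4}$, long before any slow mode can respond.

Section~\ref{defs} fixes notation and lists the results that we quote, and
Section~\ref{dyn} describes the class of dynamics. Our results are stated in
Section~\ref{main} and proved in Section~\ref{proofs}. The proofs use a static
fact, called statement (R), which says that from a distance every local move
looks like a multiple of a single spin flip. It is established in
Appendix~\ref{appR}, with the help of a lattice lemma from Appendix~\ref{approute}.

Several ideas in the proofs have earlier sources. Statement (R) rests on the
four-arm coupling of~\cite{gps13} and on a local surgery in the manner of Aizenman
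and Grimmett~\cite{ag}. The idea of controlling decorrelation by a differential
inequality for a dynamical four-arm event is due to Tassion and
Vanneuville~\cite{tv}. We apply it to an auxiliary dynamics that performs a single
move in disjoint blocks. We then return to the true dynamics by a comparison of
resolvents, of a kind familiar from particle systems~\cite{lqsy}. This comparison
allows us to ignore the slow modes altogether. The first and second moment
arguments for dimensions follow~\cite{ss}.

The universality proved here concerns the dynamics only. The equilibrium measure
is always Bernoulli percolation, and we obtain nothing new about static
universality or about dependent models. Convergence to the scaling limit is proved for
finite-dimensional distributions, not in a path topology.

\section{Preliminary Definitions} \label{defs}

We write $c,C$ for positive constants, which may change from line to line and may
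depend on the dynamics and on other fixed data. The symbol $\asymp$ means equality
up to such constants. Radii are rounded to integers when necessary.

\subsection{Colorings and Patterns}

Let $\T$ be the triangular lattice, with sites drawn as hexagons, and let $|x|$ be
the graph distance from $x$ to the origin. Put $H_r=\{|x|\le r\}$ and
$S_r=\{|x|=r\}$. Under $\Pp$, each site is independently blue or yellow with
probability $1/2$. We write $\langle f,g\rangle=\E[fg]$.

A finite set $B$ is {\bf pivotal} for an event if the occurrence of the event can
be changed by recoloring $B$. This depends only on the colors outside $B$.
Recoloring one site at a time gives
\begin{equation} \label{finite-energy}
\Pp(B \text{ is pivotal}) \le 2^{|B|}\sum_{y\in B}\Pp(y\text{ is pivotal}).
\end{equation}

The {\bf pattern} $\pi_r(\omega)$ of a coloring $\omega$ consists of the colors on
$S_r$, together with the partition of $S_r$ into classes of sites joined by
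monochromatic paths in $H_r$. Connections between sites outside $H_{r-1}$ depend on
the coloring of $H_r$ only through its pattern.

\subsection{Arm Events}

An arm of the annulus $\{m\le |y|\le n\}$ is a monochromatic path in it from $S_m$
to $S_n$. Let $A_{p,q}(m,n)$ be the event that there are $p$ disjoint blue arms and
$q$ disjoint yellow arms, where $p+q\ge1$. Let $A_4(m,n)$ be the event that there
are four arms of alternating colors. Their probabilities are $\alpha_{p,q}(m,n)$
and $\alpha_4(m,n)$. These events are taken to be certain if $n\le m$. The inner
radius is always at least a constant $m_0$, large enough for the event to be
possible, and $\alpha(n)$ stands for $\alpha(m_0,n)$. We use the following facts.

\begin{itemize}
\item[(A1)] For each of these events, $\alpha(l,m)\alpha(m,n)\asymp\alpha(l,n)$
when $l\le m\le n$, and $\alpha(m,2m)\ge c$; see~\cite{kesten,nolin}.
\item[(A2)] $\alpha_{p,q}(n)=n^{-\xi_{p,q}+o(1)}$. Here $\xi_{1,0}=5/48$~\cite{lsw},
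and $\xi_{p,q}=((p+q)^2-1)/12$ if $p,q\ge1$~\cite{sw}. The exponents $\xi_{p,0}$
exist by~\cite{bn}, and $\xi_{2,0}=0.3566\ldots$~\cite{nqsz}.
\item[(A3)] For every $\eta>0$,
$c(m/n)^{5/4+\eta}\le\alpha_4(m,n)\le C(m/n)^{5/4-\eta}$. An arm confined to a
half-plane crosses an annulus of radii $m<n$ centered on its boundary with
probability at most $C(m/n)^{1/3-\eta}$; see~\cite{sw,nolin}.
\end{itemize}

\subsection{The Scaling Limit for Independent Updates}

A {\bf quad} $Q$ is a simple polygon with two disjoint marked boundary arcs.
Let $X^n_Q$ be the indicator that the blue hexagons contain a path in $nQ$ joining
the two marked arcs. A sequence of events $(E_n)$ is {\bf macroscopic} if, for every
$\eta>0$, there are quads $Q_1,\dots,Q_m$ and a Boolean function $F$ with
\[
\limsup_{n\to\infty}\Pp\big(\one_{E_n}\ne F(X^n_{Q_1},\dots,X^n_{Q_m})\big)\le\eta .
\]

Let $L^0$ be the dynamics that resamples each site at rate $1$. Let $\tau_n$ be the
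time unit used in~\cite{gps18} for mesh size $1/n$. It satisfies
\[
\tau_n\asymp \frac{1}{n^2\alpha_4(n)}=n^{-3/4+o(1)} .
\]
We quote three results.

\begin{itemize}
\item[(B1)] Under $L^0$, the finite-dimensional distributions of
$(X^n_Q(\omega_{t\tau_n}))_{Q,\,t\ge0}$ converge to those of a process
$(X_Q(t))_{Q,\,t\ge0}$. These are the crossing indicators of
{\bf continuum dynamical percolation}. This is the main result of~\cite{gps18},
combined with the fact that crossing events are continuity sets~\cite{ssm}.
\item[(B2)] Under $L^0$, $\Cov(X^n_Q(\omega_0),X^n_Q(\omega_{t_n}))\to0$ whenever
$t_n/\tau_n\to\infty$; see~\cite[Section~8]{gps10}.
\item[(B3)] For fixed $\lambda>1$, the sequence $(A_4(n,\lambda n))_n$ is
macroscopic; see~\cite[Section~2.4]{gps13} and~\cite{ssm}.
\end{itemize}

\section{Local Dynamics} \label{dyn}

\subsection{Moves and Clocks}

Fix a subgroup $\Gamma$ of finite index in $\T$ and a radius $k\ge2$. A {\bf move}
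is a pair $(a,b)$ of distinct colorings of $H_k$ that agree on $S_k$. Give each move
a rate $\kappa(a,b)\ge0$. For every $x\in\Gamma$ and every move there is an
independent Poisson clock of rate $\kappa(a,b)$. When it rings and the {\bf window}
$x+H_k$ is colored $a$, the window is recolored $b$. This defines a Markov process
$(\omega_t)$, whose generator $L$ has the local functions as a core~\cite{liggett}.

\begin{definition}
The process is a {\bf local dynamics} if $\Pp$ is invariant. It is {\bf active} if
$\pi_k(a)\ne\pi_k(b)$ for some move with $\kappa(a,b)>0$.
\end{definition}

We always start from $\Pp$. By invariance, a local function $g$ satisfies
\begin{equation} \label{dirichlet}
\langle g,-Lg\rangle=\frac12\sum_{x\in\Gamma}\sum_{(a,b)}\kappa(a,b)\,
\E\Big[\one_{\{\omega|_{x+H_k}=a\}}\big(g(\omega^{x,b})-g(\omega)\big)^2\Big],
\end{equation}
where $\omega^{x,b}$ is the result of the move. Reversibility is not needed for this.

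The dynamics $L^0$ is active. So is any constrained spin-flip dynamics that can flip
a site of a straight blue line drawn on a yellow background. An example of an inactive
dynamics is the one that flips a site only when its six neighbors form at most two
monochromatic arcs.

In the {\bf exclusion process} with kernel $J$, a probability measure on
$\T\setminus\{0\}$, a blue site $x$ and a yellow site $x+y$ exchange colors at rate
$J(y)$. The measure $\Pp$ is invariant, and the analogue of~(\ref{dirichlet})
holds~\cite{liggett}. Every jump vector $y$ gives a move that changes the pattern.
Indeed, draw a straight blue line through $0$, not parallel to $y$, on a yellow
background. The jump from $0$ to $y$ cuts the line. If $J$ has finite support, the
exclusion process is therefore an active local dynamics.

\subsection{The Effect of a Move at a Distance}

For $\rho>k$ and distinct patterns $\pi,\pi'$ on $S_\rho$, define
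\[
m^L_\rho(\pi,\pi')=\sum_{(a,b)}\kappa(a,b)\,
\Pp\big(\omega|_{H_k}=a,\ \pi_\rho(\omega)=\pi,\ \pi_\rho(\omega^{0,b})=\pi'\big).
\]
This is the rate at which the moves at the origin turn $\pi$ into $\pi'$. It does not
change if we describe the same moves in a larger window.

In a large enough window, $L^0$ can be described with the same group $\Gamma$: its
moves flip one site of a fixed fundamental domain, at rate $1/2$ per site. We write
$\kappa^0$ for these rates and $m^0_\rho$ for the resulting measure. A flip changes
$\pi_\rho$ exactly when four alternating arms join the flipped site to $S_\rho$.
Hence the total variation norm satisfies $\|m^0_\rho\|\asymp\alpha_4(\rho)$.

\section{Main Results} \label{main}

We begin with the static statement that defines the speed of a dynamics. It is proved
in Appendix~\ref{appR}. Lemmas~\ref{layer} and~\ref{defects} do not depend on it.

\begin{itemize}
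\item[(R)] For every local dynamics $L$ there is a constant $v=v(L)\ge0$ such that
\[
\|m^L_\rho-v\,m^0_\rho\|=o(\alpha_4(\rho))\qquad\text{as }\rho\to\infty .
\]
Moreover, $v>0$ if and only if $L$ is active.
\end{itemize}

\subsection{Preliminary Results}

The first lemma says that few pivotal sites lie near any given line.

\begin{lemma} \label{layer}
Fix a quad $Q$, a radius $R$ and a finite union $Z$ of line segments. Let $p_x$ be
the probability that $x+H_R$ is pivotal for $X^n_Q$. Then $\sum_xp_x\le C/\tau_n$.
For $\eps\in(0,1)$ and $n$ large, the sum of $p_x$ over the sites within distance
$\eps n$ of $nZ$ is at most $C\eps^{1/40}/\tau_n$.
\end{lemma}

The second is a form of the known fact that a pivotal site for an arm event carries
four arms with boundedly many defects (compare~\cite{nolin}).

\begin{lemma} \label{defects}
Suppose that a set $B$ is pivotal for $A_{p,q}(r,n)$. Consider disjoint concentric
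annuli that surround $B$ and lie in a ball contained in $\{r<|y|<n\}$. All but at most
$p+q-1$ of them are crossed by four alternating arms.
\end{lemma}

The third lemma allows one dynamics to be replaced by another. We denote by $vL^0$
the dynamics $L^0$ run at speed $v$.

\begin{lemma} \label{replace}
Let $L$ be a local dynamics and $v=v(L)$. Fix quads $Q_1,\dots,Q_m$, an integer $j$
and $K<\infty$. For each $n$, let $F_n$ be a function, with values in $[-1,1]$, of the
variables $X^n_{Q_l}(\omega_{t_i})$, where $t_1,\dots,t_j\in[0,K\tau_n]$. Then the
expectations of $F_n$ under $L$ and under $vL^0$ differ by $o(1)$.

The same is true if $F_n$ depends on two copies of the process that start from the
same coloring and use independent clocks.
\end{lemma}

\subsection{The Main Theorems}

Our first theorem identifies the scaling limit of every local dynamics.

\begin{theorem} \label{thm-limit}
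Let $L$ be a local dynamics and $v=v(L)$. As $n\to\infty$, the finite-dimensional
distributions of $(X^n_Q(\omega_{t\tau_n}))_{Q,\,t\ge0}$ converge to those of
$(X_Q(vt))_{Q,\,t\ge0}$. The speed $v$ is positive if and only if $L$ is active.
\end{theorem}

\begin{remark}
In the static limit, the crossing events and the loops of~\cite{cn} determine each
other~\cite{gps13,hs}. Theorem~\ref{thm-limit} can therefore be read as describing
the joint limit of the full loop ensembles at finitely many times.
\end{remark}

The next theorem shows that $\tau_n$ is the sharp decorrelation time. Applied to
nearest-neighbor exclusion, it answers the question of~\cite{bgs}.

\begin{theorem} \label{thm-noise}
Let $L$ be an active local dynamics and let $(E_n)$ be macroscopic.
\begin{enumerate}
\item If $t_n/\tau_n\to0$, then
$\Pp(\one_{E_n}(\omega_0)\ne\one_{E_n}(\omega_{t_n}))\to0$.
\item If $t_n/\tau_n\to\infty$, then
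$\Cov(\one_{E_n}(\omega_0),\one_{E_n}(\omega_{t_n}))\to0$.
\end{enumerate}
\end{theorem}

Let ${\cal E}_{p,q}$ be the set of times $t\in[0,1]$ at which $\omega_t$ contains $p$
disjoint infinite blue paths and $q$ disjoint infinite yellow paths.

\begin{theorem} \label{thm-times}
Consider an active local dynamics, or an exclusion process with an arbitrary kernel.
If $\xi_{p,q}<3/4$, then almost surely
\[
\dim_H{\cal E}_{p,q}=1-\tfrac43\,\xi_{p,q}.
\]
If $\xi_{p,q}>3/4$, then ${\cal E}_{p,q}$ is almost surely empty.
For an inactive local dynamics, all the sets ${\cal E}_{p,q}$ are almost surely empty.
\end{theorem}

The resulting dimensions are as follows.
\[
\begin{array}{c|cccc}
(p,q) & (1,0) & (1,1) & (2,0) & (2,1)\\ \hline
\dim_H{\cal E}_{p,q} & 31/36 & 2/3 & 0.524\ldots & 1/9
\end{array}
\]
Given Cai's recent value $\xi_{3,0}=0.769\ldots$~\cite{cai}, no other case occurs, up
to an exchange of colors. For $L^0$, the first two values are those
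of~\cite{gps10} and~\cite{tv}. For exclusion, Theorem~\ref{thm-times} removes the
restriction on the kernel in~\cite{gv} and gives the exact dimension.

The problem in~\cite{gv} was also posed on the square lattice. There we use a separate
short argument that needs no conformal invariance.

\begin{theorem} \label{thm-square}
Start from critical bond percolation on ${\mathbb Z}^2$, and let each pair of edges
with a common endpoint exchange states at rate $1$. Almost surely, the times at which
there is an infinite open cluster form a set of positive Hausdorff dimension.
\end{theorem}

\section{Proofs} \label{proofs}

\noindent{\bf Proof of Lemma~\ref{layer}.}
Only sites in $nQ$, or within a bounded distance of it, contribute. Let $x$ be at
distance of order $d\ge1$ from $\partial(nQ)$, and of order $D\ge d$ from the nearest
vertex of $nQ$. We count the ends of the marked arcs as vertices. For dyadic $d$ and
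$D$ there are $O(dD)$ such sites.

If $x+H_R$ is pivotal, then four alternating arms go from $x+S_{R+1}$ to distance
$d/2$. In addition, a blue arm confined to a half-plane goes from distance $2d$ to a
distance of order $D$. By (A1) and (A3),
\[
p_x\le C\alpha_4(n)(n/d)^{5/4+\eta}(d/D)^{1/3-\eta}.
\]
Take $\eta=1/60$. Summing over these sites and over $D\le Cn$ gives
$Cn^2\alpha_4(n)(d/n)^{1/20}$ for each dyadic $d$. This proves the first claim.

It also shows that the sites with $d\le\sqrt\eps\,n$ contribute at most
$C\eps^{1/40}/\tau_n$. There are $O(\eps n^2)$ other sites within distance $\eps n$ of
$nZ$, and each has $p_x\le C\eps^{-2/3}\alpha_4(n)$. This proves the second claim. \qed

\bigskip

\noindent{\bf Proof of Lemma~\ref{defects}.}
An annulus without four alternating arms is crossed by at most two interfaces. It then
contains a circuit around $B$ made of at most one blue arc and one yellow arc. If no
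interface crosses, there is a monochromatic circuit. If two cross, duality in each of
the two sectors between them gives a monochromatic path from one interface to the other,
and these paths can be joined along the interfaces.

Suppose that $p+q$ of the annuli contain such a circuit, and that $A_{p,q}(r,n)$ holds
for some coloring of $B$. We claim that there are $p$ disjoint blue arms avoiding $B$.
If not, Menger's theorem gives a set $Y$ of fewer than $p$ sites that meets every blue
arm avoiding $B$. One of the $p$ given blue arms misses $Y$, and so does one of the
circuits. This arm must visit $B$, so it meets the circuit, necessarily in its blue arc.
Replace the part of the arm between its first and last visits to the circuit by a piece
of that arc. The result is a blue arm that avoids both $B$ and $Y$, a contradiction.

The same argument gives $q$ disjoint yellow arms avoiding $B$. Hence $B$ is not
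pivotal. \qed

\bigskip

\noindent{\bf Proof of Lemma~\ref{replace}.}
Describe $L$ and $L^0$ with the same $\Gamma$ and $k$. For $\theta\in[0,1]$, the rates
$\theta\kappa+(1-\theta)v\kappa^0$ define a local dynamics, since invariance of $\Pp$ is
a linear condition on the rates. Denote its expectation by $\E_\theta$, and put
$T=K\tau_n$. The Margulis--Russo formula for Poisson processes~\cite{lp} gives
\begin{equation} \label{russo}
\frac{d}{d\theta}\E_\theta F_n=\sum_{x\in\Gamma}\int_0^T
\sum_{(a,b)}(\kappa-v\kappa^0)(a,b)\,\E_\theta[DF_n]\,ds .
\end{equation}
Here $DF_n$ is the change in $F_n$ caused by adding a ring of the clock $(x,a,b)$ at
time $s$. We show that~(\ref{russo}) tends to $0$ uniformly in $\theta$. Below,
$(\omega_t)$ is the process without the added ring, so each $\omega_t$ has law $\Pp$.

The added ring can affect a site only through a time-ordered chain of rings with
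successively overlapping windows. A chain of length $l$ from $x$ exists with probability
at most $(CT)^l$. This bound justifies~(\ref{russo}) in infinite volume. Since
$T=n^{-3/4+o(1)}$, it also gives a constant $R$ with two properties. First, the sites $x$
at distance more than $R$ from all the quads $nQ_l$ contribute $o(1)$ in total. Second,
outside an event of probability $O(n^{-10})$, the effect of the added ring stays in
$x+H_R$ up to time $T$. Outside that event, $DF_n\ne0$ forces $x+H_R$ to be pivotal
for some $X^n_{Q_l}$ in some $\omega_{t_i}$.

Fix $\eps>0$. By Lemma~\ref{layer}, the sites within distance $\eps n$ of the boundary
of some $nQ_l$ contribute at most $C\eps^{1/40}+o(1)$ to~(\ref{russo}).

Let $x$ be one of the $O(n^2)$ remaining sites, and fix $\rho>R$. If $x+H_\rho$ is
pivotal for one of the crossings, then the translate of $A_4(\rho+1,\eps n/2)$ by $x$
occurs, and likewise with $R$ in place of $\rho$. Let $\cal N$ be the event that no
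clock whose window meets $x+H_\rho$ rings during $[0,T]$.

We first bound the contribution of ${\cal N}^c$. Adding one ring at a given place and
time produces a coloring whose law has density at most $2$ with respect to $\Pp$. By
invariance, this remains true at all later times. The Mecke formula, applied to the rings
near $x$, therefore gives
\[
\Pp_\theta({\cal N}^c,\ DF_n\ne0)\le C\rho^2\,T\,\alpha_4(R+1,\eps n/2)+O(n^{-10}).
\]
For fixed $\rho$ and $\eps$, the total contribution to~(\ref{russo}) is
$O(n^2T^2\alpha_4(n))+o(1)=o(1)$.

Now condition on $\cal N$. The coloring of $x+H_\rho$ is then constant in time, uniformly
distributed, and independent of the evolution outside. Condition on that evolution too.
Let $G(\pi,\pi')\in[-1,1]$ be the value of $F_n$ when the pattern of $x+H_\rho$ is $\pi$
before time $s$ and $\pi'$ afterwards. The conditional expectation of
$\sum_{(a,b)}(\kappa-v\kappa^0)(a,b)\,DF_n$ equals
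\[
\sum_{\pi\ne\pi'}(m^L_\rho-vm^0_\rho)(\pi,\pi')\,\big(G(\pi,\pi')-G(\pi,\pi)\big).
\]
Its absolute value is at most $2\|m^L_\rho-vm^0_\rho\|$. It vanishes unless the translate
of $A_4(\rho+1,\eps n/2)$ occurs at one of the times $t_i$, an event whose unconditional
probability is at most $j\,\alpha_4(\rho+1,\eps n/2)$. By (A1) and (A3), the total
contribution of $\cal N$ is at most
\[
Cn^2T\,\alpha_4(\rho+1,\eps n/2)\,\|m^L_\rho-vm^0_\rho\|
\le C_\eps\,\frac{\|m^L_\rho-vm^0_\rho\|}{\alpha_4(\rho)} .
\]
Let $n\to\infty$, then $\rho\to\infty$ using (R), and finally $\eps\to0$.

For two copies, (\ref{russo}) has one sum for each copy, and we let $\cal N$ refer to the
clocks of both. The rest of the argument is unchanged. \qed

\bigskip

\noindent{\bf Proof of Theorem~\ref{thm-limit}.}
Combine Lemma~\ref{replace} with (B1) and (R). \qed

\bigskip

\noindent{\bf Proof of Theorem~\ref{thm-noise}.}
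By stationarity and the definition of a macroscopic sequence, we may replace $\one_{E_n}$
by a Boolean function $F$ of $X_1,\dots,X_m$, where $X_l=X^n_{Q_l}$. By
Lemma~\ref{layer}, the expected number of changes of $X_l$ during $[0,t]$ is at most
$Ct/\tau_n$. This proves the first part.

For the second part, put $\bar F=F-\E F$ and fix $K$. The semigroup $e^{tL}$ is a
contraction of $L^2(\Pp)$. So for $t\ge K\tau_n$,
\[
|\Cov(F(\omega_0),F(\omega_t))|\le\|e^{tL}\bar F\|_2\le\|e^{K\tau_nL}\bar F\|_2 .
\]
The square of the right side is the covariance of $F$ between two copies of the process at
time $K\tau_n$. By Lemma~\ref{replace}, it equals ${\cal C}(F,F)+o(1)$, where
\[
{\cal C}(f,g)=\Cov\big(f,\,e^{2vK\tau_nL^0}g\big).
\]

The form $\cal C$ is symmetric and positive semidefinite. By Harris' inequality it is
nonnegative on pairs of increasing functions. We now use a device of Newman~\cite{newman}.
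With $W=\sum_lX_l$, both $W+F$ and $W-F$ are increasing, so ${\cal C}(W+F,W-F)\ge0$. Thus
\[
{\cal C}(F,F)\le{\cal C}(W,W)\le\Big(\sum_l{\cal C}(X_l,X_l)^{1/2}\Big)^2 .
\]
Since $v>0$, (B2) shows that the right side tends to $0$ as $n\to\infty$ and then
$K\to\infty$. \qed

\bigskip

\noindent{\bf Proof of Theorem~\ref{thm-times}.}
Write $A,\alpha,\xi$ for $A_{p,q},\alpha_{p,q},\xi_{p,q}$, and put $j=p+q$ and
$\beta=4\xi/3$. By compactness, $t\in{\cal E}_{p,q}$ if and only if there is an $r$ such
that $\omega_t\in A(r,n)$ for all $n$.

\medskip
\noindent{\it 1. Inactive dynamics.}
Choose $T$ so small that the windows of the clocks ringing during $[0,T]$ almost surely
form only finite connected components. Call a site fixed if it lies in the interior
$x+H_{k-1}$ of none of these windows. No ring changes the pattern of its window, and a
finite path meets only finitely many components. Hence the monochromatic connections
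between fixed sites are the same at all times in $[0,T]$. Every infinite path contains
infinitely many fixed sites, and there is no infinite cluster at time $0$. So there is
none during $[0,T]$, and by stationarity there is none at any time.

\medskip
\noindent{\it 2. The upper bound.}
For a large even integer $\lambda$, consider the annuli
\[
{\mathbb A}_i(x)=\{y:\lambda^i\le|y-x|\le\lambda^{i+1}/2\},\qquad i\ge1 .
\]
Let $U(x,\rho)$ be the event that all but at most $j-1$ of the annuli with
$\lambda^{i+1}\le\rho$ are crossed by four alternating arms. There are at most
$C(\log\rho)^{j}$ choices of the exceptional annuli. So, by independence and (A3), for any
$\eta>0$ and all sufficiently large $\lambda$,
\begin{equation} \label{static-U}
\Pp(U(x,\rho))\le C\rho^{-5/4+\eta}.
\end{equation}

Fix $r$, and let $y$ be pivotal for $A(r,n)$. If $2r\le|y|\le n/2$, Lemma~\ref{defects}
shows that the three independent events
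\begin{equation} \label{three}
A(r,|y|/2),\qquad U(y,|y|/4),\qquad A(2|y|,n)
\end{equation}
all occur. This has probability at most $C\alpha(r,n)|y|^{-5/4+\eta}$.

If $|y|>n/2$ and $y$ is at distance $d$ from $S_n$, then $A(r,n/4)$ and $U(y,d/2)$ occur.
Moreover, for one of the two colors of $y$, an arm passes through $y$. Since $H_n$ is
convex, this gives an arm in a half-plane from distance $2d$ to distance $n/8$ around $y$.
The probability is at most $C\alpha(r,n)(d+1)^{-5/4+\eta}((d+1)/n)^{1/3-\eta}$.
Finally, each of the boundedly many sites with $|y|<2r$ is pivotal with probability at most
$C\alpha(r,n)$. Summing, and letting $\eta$ be small, we get
\[
\sum_y\Pp(y\text{ is pivotal for }A(r,n))\le n^{3/4-\xi+o(1)} .
\]

By~(\ref{finite-energy}), the expected number of changes of $\one_{A(r,n)}(\omega_t)$ per
unit time is at most a constant times this sum. This also holds for exclusion with any
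kernel, since an exchange consists of two flips and each site takes part in exchanges at
rate at most $2$.

Therefore $A(r,n)$ occurs at some time in a given interval of length $n^{-3/4}$ with
probability at most $n^{-\xi+o(1)}$. Cover $[0,1]$ by such intervals, let $n\to\infty$, and
take the union over $r$. We obtain $\dim_H{\cal E}_{p,q}\le1-\beta$ if $\beta<1$, and
${\cal E}_{p,q}=\emptyset$ if $\beta>1$.

\medskip
\noindent{\it 3. An auxiliary dynamics.}
Fix a move $(a,b)$ of positive rate that changes the pattern. Choose a subgroup
$\Gamma'\subset\Gamma$ of finite index whose windows are pairwise disjoint. Call these
windows, and each remaining single site, {\bf blocks}.

For a window $B$, let $M_B$ be the generator that exchanges the colorings $a$ and $b$ of
$B$ at rate $1$. For a single site, put $M_B=0$. For every block, let $N_B$ be the generator
that resamples $B$ at rate $1$. All these operators are self-adjoint and nonpositive, and
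they commute. Both $M=\sum_BM_B$ and $N=\sum_BN_B$ are active local dynamics.

Given a family $\cal B$ of blocks and an event $E$ that depends on finitely many sites, set
\[
T_{s,t}=\exp\Big(tM+s\sum_{B\in\cal B}N_B\Big),\qquad
[E]_{s,t}=\langle\one_E,T_{s,t}\one_E\rangle .
\]
Thus $[E]_{s,t}$ is the probability that $E$ holds both before and after the evolution
$T_{s,t}$. It is increasing in $E$ and, by the spectral theorem, nonincreasing in $s$ and in
$t$. It is multiplicative for events that depend on disjoint sets of blocks.

\begin{lemma} \label{dynamic-four}
For every $\eta>0$, one can choose $\lambda>8k$ so that the following holds. Let
$0<t\le1$, $\rho\ge t^{-4/3}$ and $d\ge1$. If $\cal B$ contains all the blocks that meet
$x+H_{d-1}$, then
\[
\int_0^\infty e^{-s}\,[U(x,\rho)]_{s,t}\,ds\le
C\rho^{-5/2+\eta}\,t^{-5/3}\,(t+d^{-3/4}).
\]
\end{lemma}

\noindent{\bf Proof.}
Let $\eta'>0$ be small, and let $E_i$ be the event that ${\mathbb A}_i(x)$ is crossed by
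four alternating arms. By (A3), we can choose $\lambda$ so that
$\Pp(E_i)\le\lambda^{-5/4+\eta'}$. The same bound then holds for $[E_i]_{s,t}$.

Apply Theorem~\ref{thm-noise} and (B3) to $M$ and to $N$. Since $\Gamma'$ has finite index,
the conclusion is uniform in $x$. For all $i$ beyond a constant we obtain the better bound
\[
[E_i]_{s,t}\le\lambda^{-5/2+3\eta'}
\]
in each of two cases. The first is $t\ge(\lambda^i)^{-3/4+\eta'}$. The second is that
$s\ge(\lambda^i)^{-3/4+\eta'}$ and $\lambda^{i+1}\le d$.

No block meets two of the annuli. If $U(x,\rho)$ holds before and after the evolution, then
$E_i$ holds at both moments for all but at most $2j$ indices $i$. Sum over the choices of
these indices and multiply the bounds for the others.

Put $\ell_u=u^{-4/3}$ and $d'=\min(d,\ell_t)$. Up to errors of order $\eta'$ in the
exponents, each annulus gives one factor $\lambda^{-5/4}$. It gives a second such factor if
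its radius lies between $\ell_t$ and $\rho$, or between $\ell_s$ and $d'$. Since
$d'\le\ell_t\le\rho$, we get, for $s\le1$,
\[
[U(x,\rho)]_{s,t}\le C\rho^{O(\eta')}\,\rho^{-5/4}\,(\ell_t/\rho)^{5/4}\,
\min\{1,(\ell_s/d')^{5/4}\}.
\]
For $s>1$ we use the bound at $s=1$. The last factor equals
$\min\{1,(s\,d'^{\,3/4})^{-5/3}\}$, so its integral against $e^{-s}ds$ is at most
$Cd'^{-3/4}\le C(t+d^{-3/4})$. Choosing $\eta'$ small proves the lemma. \qed

\medskip
The next lemma shows that, above the scale $\ell_t$, the auxiliary dynamics decorrelates the
arm event up to a constant factor, uniformly in the outer radius.

\begin{lemma} \label{bootstrap}
For every $\eps\in(0,1)$ there are $C_0$ and $K$ such that
\[
[A(r,n)]_{0,t}\le2C_0\,\alpha(r,n)^2
\qquad\text{whenever } 0<t\le1 \text{ and } n\ge r\ge Kt^{-4/3-\eps}.
\]
\end{lemma}

\noindent{\bf Proof.}
By (A1), choose $C_0$ so that $C_0\alpha(r,n)^2\ge1$ when $n\le8r$, and
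$\alpha(2r,n/2)^2\le C_0\alpha(r,n)^2$ always. We use induction on $n-r$, and may assume
$n>8r$.

Let $\cal B$ consist of the blocks that meet ${\mathbb A}=\{2r\le|y|\le n/2\}$, and put
$f=\one_{A(r,n)}$. The event $A(r,n)$ is contained in $A(2r,n/2)$, which depends only on
these blocks. As $s\to\infty$ they are resampled completely, so
\begin{equation} \label{endpoint}
\lim_{s\to\infty}[A(r,n)]_{s,t}\le\alpha(2r,n/2)^2 .
\end{equation}

Next, $-\partial_s[A(r,n)]_{s,t}=\sum_{B\in\cal B}\langle f,-N_BT_{s,t}f\rangle$. Fix $B$,
and let $P_B$ be the event that $B$ is pivotal for $A(r,n)$. Let $V$ be the product of the
factors of $T_{s/2,t/2}$ that belong to the other blocks, and put $g=Vf$. On functions of
$B$ with mean zero, the factor $e^{sN_B+tM_B}$ has norm at most $e^{-s}$. Hence
\[
\langle f,-N_BT_{s,t}f\rangle\le e^{-s}\,\E[\Var_Bg],
\]
where $\Var_B$ is the variance over the coloring of $B$ alone. Since $V$ is a Markov
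operator that does not act on $B$, the oscillation of $g$ over the colorings of $B$ is at
most $V\one_{P_B}$. Consequently
\begin{equation} \label{derivative}
\langle f,-N_BT_{s,t}f\rangle\le e^{-s}\,\|V\one_{P_B}\|_2^2=e^{-s}\,[P_B]_{s,t}.
\end{equation}

Choose a site $y\in B\cap{\mathbb A}$, and let $d_y\ge1$ be its distance from the complement
of $\mathbb A$. By Lemma~\ref{defects}, $P_B$ implies the three events in~(\ref{three}).
If $K$ is large, they depend on disjoint sets of blocks. Monotonicity in $s$, the induction
hypothesis and (A1) give
\[
[P_B]_{s,t}\le CC_0^2\,\alpha(r,n)^2\,[U(y,|y|/4)]_{s,t}.
\]
Integrate~(\ref{derivative}) over $s$, and use~(\ref{endpoint}) and
Lemma~\ref{dynamic-four}. This yields
\[
\frac{[A(r,n)]_{0,t}}{\alpha(r,n)^2}\le
C_0+CC_0^2\sum_{y\in{\mathbb A}}|y|^{-5/2+\eta}\,t^{-5/3}\,(t+d_y^{-3/4}).
\]

We have $\sum_{y\in\mathbb A}|y|^{-5/2+\eta}\le Cr^{-1/2+\eta}$. Summing ring by ring, and
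treating the two boundaries of $\mathbb A$ separately, we also have
$\sum_{y\in\mathbb A}|y|^{-5/2+\eta}d_y^{-3/4}\le Cr^{-5/4+\eta}$. The sum in the last
display is therefore at most
\[
Cr^\eta\big((\ell_t/r)^{1/2}+(\ell_t/r)^{5/4}\big).
\]
The hypothesis on $r$ implies $\ell_t/r\le r^{-\eps/3}$. With $\eta=\eps/12$, the sum is at
most $Cr^{-\eps/12}\le CK^{-\eps/12}$. None of the constants $C$ depends on $K$, so taking
$K$ large closes the induction. \qed

\medskip
Now let $f_n=\one_{A(m_0,n)}$ and $r=Kt^{-4/3-\eps}$. For $n\ge r$,
\[
[A(m_0,n)]_{0,t}\le\alpha(r/2)\,[A(r,n)]_{0,t}\le C\alpha(n)^2/\alpha(r).
\]
For $n<r$ the final bound is trivial. By (A2) and monotonicity in $t$, we conclude that for
every $\eps>0$ and all $n$ and $t$,
\begin{equation} \label{aux-bound}
\langle f_n,e^{tM}f_n\rangle\le C\,\min(t,1)^{-\beta-\eps}\,\alpha(n)^2 .
\end{equation}

\medskip
\noindent{\it 4. The lower bound.}
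Assume that $\beta+\eps<1$, and let $L$ be the generator of the true dynamics. Keep in $M$
only the blocks that meet $H_n$. This makes $M$ bounded and does not
affect~(\ref{aux-bound}). Retaining in~(\ref{dirichlet}) only the move $(a,b)$ at the sites
of $\Gamma'$, we get
\[
\langle g,-Lg\rangle\ge\kappa_0\,\langle g,-Mg\rangle,\qquad \kappa_0=\kappa(a,b)/2 .
\]
This holds for local $g$, and therefore on the whole domain of $L$. The same is true for an
exclusion process with any kernel, using one of its jump vectors.

For $0<\tau\le1$, put $g=(\tau^{-1}-L)^{-1}f_n$. Then
$\langle f_n,g\rangle\ge\langle g,(\tau^{-1}-\kappa_0M)g\rangle$, and so
\[
\langle f_n,g\rangle\le2\langle f_n,g\rangle-\langle g,(\tau^{-1}-\kappa_0M)g\rangle
\le\langle f_n,(\tau^{-1}-\kappa_0M)^{-1}f_n\rangle .
\]
Write both resolvents as Laplace transforms. The function $\langle f_n,e^{tL}f_n\rangle$ is
nonnegative, so~(\ref{aux-bound}) gives
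\begin{equation} \label{true-bound}
\int_0^\tau\Pp\big(\omega_0,\omega_t\in A(m_0,n)\big)\,dt
\le e\int_0^\infty e^{-t/\tau}\langle f_n,e^{\kappa_0tM}f_n\rangle\,dt
\le C\tau^{1-\beta-\eps}\alpha(n)^2 .
\end{equation}

Consider the random measures $\mu_n(dt)=f_n(\omega_t)\,dt/\alpha(n)$ on $[0,1]$. Their
expected mass is $1$. Fix $0<\gamma<1-\beta-\eps$. Summing~(\ref{true-bound}) over dyadic
$\tau$ shows that the expected energy
$\E\iint|t-s|^{-\gamma}\mu_n(ds)\mu_n(dt)$ is bounded in $n$. The energy dominates the square
of the mass. By the Paley--Zygmund and Markov inequalities, with probability bounded below,
$\mu_n$ has mass at least $1/2$ and energy at most a constant. With positive probability
this happens for infinitely many $n$.

On that event, a subsequential weak limit is a nonzero measure of finite energy. It is
carried by the closure of $\{t:f_n(\omega_t)=1\}$ for every $n$. Taking these closures adds
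only countably many jump times, and the measure has no atoms. It is therefore carried by
${\cal E}_{p,q}$, and Frostman's lemma gives $\dim_H{\cal E}_{p,q}\ge\gamma$.

Finally, the process is a function of the initial colors and the clocks that commutes with
the translations in $\Gamma$. It is thus ergodic under these translations, which leave
${\cal E}_{p,q}$ unchanged. Hence the dimension is almost surely constant. Letting
$\eps\to0$ and $\gamma\uparrow1-\beta$ completes the proof. \qed

\bigskip

\noindent{\bf Proof of Theorem~\ref{thm-square}.}
Let $f_n$ be the indicator that $0$ is connected to the boundary of $[-n,n]^2$. It is proved
in~\cite[Section~9]{gps10} that, for independent resampling of the edges and some $\beta<1$,
\begin{equation} \label{gps-square}
\langle f_n,e^{tL^0}f_n\rangle\le Ct^{-\beta}(\E f_n)^2,\qquad 0<t\le1 .
\end{equation}

For $z\in2{\mathbb Z}^2$, form a block from the eight edges that go east or north from the
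vertices of $z+\{0,1\}^2$. These blocks partition the edges. Each contains the four sides of
a face and the four edges at the vertex $z+(1,1)$. Let $M_B$ generate the exchanges within
$B$, and let $N_B$ resample $B$. Let $M$ and $N$ be their sums over the blocks that touch
neither $0$ nor the complement of $(-n,n)^2$.

Let $\cal V$ be the space of functions on the configurations of $B$ with two properties.
They do not depend on a side of the face when its other three sides are open. They do not
depend on an edge at the vertex when the other three edges there are closed. For each of the
blocks just chosen, $f_n$ belongs to $\cal V$ as a function of $B$.

A function annihilated by $M_B$ depends only on the number of open edges in $B$. If it also
belongs to $\cal V$, it takes the same value for $l$ and $l+1$ open edges. This follows from
the first property when $3\le l\le7$, and from the second when $l\le2$. The function is
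therefore constant. Since $\cal V$ is finite-dimensional, we have
$\Var_B\varphi\le C\langle\varphi,-M_B\varphi\rangle$ for $\varphi\in\cal V$.

Put $\Psi(s,t)=\langle f_n,e^{sN+tM}f_n\rangle$ for $s,t\le1$. Define $g=Vf_n$ as in the proof
of Lemma~\ref{bootstrap}. As a function of $B$, it still belongs to $\cal V$. The operator
$e^{sN_B+tM_B}$ lies between $c$ and $1$ and commutes with $M_B$. Hence
\[
\langle f_n,-N_Be^{sN+tM}f_n\rangle\le\E[\Var_Bg]
\le C\langle f_n,-M_Be^{sN+tM}f_n\rangle .
\]
Summing over $B$ gives $-\partial_s\Psi\le-C\partial_t\Psi$, where we may assume $C\ge1$.
Integrating along a segment, we obtain $\Psi(0,t)\le\Psi(t/C,0)$.

Let $f'\ge f_n$ be the indicator of an open crossing of the annulus between $[-4,4]^2$ and
the boundary of $[-n+4,n-4]^2$. It depends only on the chosen blocks. A set of $l$ edges meets
at least $l/8$ blocks, so the Fourier--Walsh expansion gives
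\[
\Psi(s,0)\le\langle f',e^{sN}f'\rangle\le\langle f',e^{sL^0/8}f'\rangle .
\]
With probability bounded below, all the edges in $[-4,4]^2$ are open at both times. Thus
(\ref{gps-square}), together with $\E f_{n-4}\le C\,\E f_n$, bounds the right side by
$Cs^{-\beta}(\E f_n)^2$.

We have obtained the analogue of~(\ref{aux-bound}). The Dirichlet form of the exclusion process
dominates that of $M$. Step~4 of the previous proof now shows that the exceptional times have
dimension at least $1-\beta$ almost surely. \qed

\appendix

\section{Proof of Statement (R)} \label{appR}

We first recall the coupling that we need. Let $D_m$ be the set of hexagons that meet the
square $[-m,m]^2$. A {\bf configuration of faces} around $D_m$ is a circuit $\Theta$
surrounding $D_m$ and made of four monochromatic paths of alternating colors, whose four
junctions lie on the boundary of $D_m$. Color the interior of $\Theta$ at random.

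Fix a constant $r\ge10$ so large that $D_r$ contains all the sites involved in the moves of
$L$ and of $L^0$ at the origin. For $m>r$, let ${\cal A}_\Theta$ be the event that each of the
four faces is joined to $D_r$ by a path of its own color. On this event, the four interfaces
that start at the junctions all reach $D_r$. Stopped there, they determine a configuration of
faces around $D_r$, inside which the coloring is unconditioned.

\begin{theorem}[{\cite[Section~3, Proposition~3.6]{gps13}}] \label{coupling}
Let $\Theta$ and $\Theta'$ be configurations of faces around $D_m$. The colorings conditioned
on ${\cal A}_\Theta$ and on ${\cal A}_{\Theta'}$ can be coupled so that, with probability at
least $1-C(r/m)^c$, they induce the same faces around $D_r$. The constants do not depend on
$\Theta$ or $\Theta'$.
\end{theorem}

The proof of (R) has three parts.

\medskip
\noindent{\it 1. Two rates describe the dynamics.}
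Inside $\Theta$, either the two blue faces are connected or the two yellow faces are. Let $W^+$
be the total rate of those moves at the origin that would turn the second situation into the
first. Let $W^-$ be the total rate of those that would do the opposite. These are bounded random
variables, and they vanish outside ${\cal A}_\Theta$.

On ${\cal A}_\Theta$, the blue faces of $\Theta$ are connected if and only if the induced blue
faces around $D_r$ are connected from the inside. So $W^\pm$ depends only on the induced faces and
the coloring within them. By Theorem~\ref{coupling}, there are bounded numbers $w^\pm_m$ such
that, uniformly in $\Theta$,
\begin{equation} \label{ratio}
\E[W^\pm\mid{\cal A}_\Theta]=w^\pm_m+O(m^{-c}).
\end{equation}
For $L^0$ the two numbers can be taken equal, because a flip is a measure-preserving involution.
Call their common value $w^0_m$.

Now let $\rho$ be much larger than $m$. Reveal $S_\rho$, and follow each interface that starts on
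$S_\rho$ inward until it returns to $S_\rho$ or reaches $D_m$. The pattern $\pi_\rho$ is determined
by the colors on $S_\rho$ and by the way in which these interfaces are paired. An even number of them
reach $D_m$, and there are three cases.

If at most two reach $D_m$, the coloring of $D_m$ has no influence on $\pi_\rho$.

If at least six do, then six alternating arms go from $D_m$ to $S_\rho$. By Reimer's inequality and
(A1), this has probability $o(\alpha_4(\rho))$ for fixed $m$.

If exactly four do, the exploration determines a configuration of faces $\Theta$ around $D_m$. It
also determines two distinct patterns $\pi^0$ and $\pi^1$. The actual pattern is $\pi^1$ if the blue
faces are connected inside $\Theta$, and $\pi^0$ otherwise. The partition of the blue sites is coarser
in $\pi^1$ than in $\pi^0$.

Let $\nu^+$ be the law of $(\pi^0,\pi^1)$ restricted to the event that the third case occurs together
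with ${\cal A}_\Theta$. Let $\nu^-$ be the corresponding law of $(\pi^1,\pi^0)$. This event implies four
alternating arms from $D_r$ to $S_\rho$, so $\|\nu^\pm\|\le C\alpha_4(\rho)$ uniformly in $m$.
By~(\ref{ratio}),
\[
m^L_\rho=w^+_m\nu^++w^-_m\nu^-+\text{error},\qquad
m^0_\rho=w^0_m(\nu^++\nu^-)+\text{error},
\]
where both errors have norm at most $(Cm^{-c}+o(1))\,\alpha_4(\rho)$ as $\rho\to\infty$. Since
$\|m^0_\rho\|\ge c\,\alpha_4(\rho)$, the numbers $w^0_m$ are bounded below for large $m$.

Split $m^0_\rho=m^{0,+}_\rho+m^{0,-}_\rho$ according to whether the blue partition becomes coarser or
finer. Let $(v^+,v^-)$ be a subsequential limit of $(w^+_m/w^0_m,\,w^-_m/w^0_m)$. Letting
$\rho\to\infty$ and then $m\to\infty$ along the subsequence, we obtain
\begin{equation} \label{two-rates}
\|m^L_\rho-v^+m^{0,+}_\rho-v^-m^{0,-}_\rho\|=o(\alpha_4(\rho)).
\end{equation}

\medskip
\noindent{\it 2. The two rates are equal.}
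Let $f=X^n_Q$, where $Q$ is a square with two opposite sides marked. Write $L=\sum_{x\in\Gamma}L_x$,
where $L_x$ generates the moves at $x$. Invariance of $\Pp$ gives $\sum_x\E[L_xf]=0$.

By Lemma~\ref{layer}, the sites within distance $\eps n$ of $\partial(nQ)$ contribute at most
$C\eps^{1/40}/\tau_n$. For any other site $x\in nQ$, condition on the coloring outside $x+H_\rho$.
Then $f$ is a function of the pattern, and it is constant unless four alternating arms go from
$x+S_{\rho+1}$ to distance $\eps n/2$. So~(\ref{two-rates}) gives
\[
\E[L_xf]=\frac{v^+-v^-}{4}\sum_y\Pp(y\text{ is pivotal for }f)
+o(\alpha_4(\rho))\,\alpha_4(\rho+1,\eps n/2).
\]
Here $y$ ranges over the fundamental domain attached to $x$, and the $o(\cdot)$ is uniform in $x$
and $n$.

Every site in the central part of $nQ$ is pivotal with probability at least
$c\,\alpha_4(n)$~\cite{kesten,nolin}. Sum over $x$ and multiply by $\tau_n$. Then let $n\to\infty$,
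$\rho\to\infty$ and $\eps\to0$, in this order. We find $v^+=v^-$. Calling this number $v$, we obtain
the estimate in (R).

\medskip
\noindent{\it 3. Positivity.}
If $L$ is inactive, then $m^L_\rho=0$ and so $v=0$. Suppose that $L$ is active. There are then a move
$(a,b)$ of positive rate and two sites $u,u'\in S_k$ of the same color that are connected within $H_k$
in exactly one of $a$ and $b$. By symmetry, assume that they are blue. They are necessarily
non-adjacent. Take $R$ from Lemma~\ref{route} below.

Suppose that $A_4(R+1,\rho)$ occurs. Follow its two blue arms from their ends $z,z'\in S_\rho$ until
they first hit $S_{R+1}$, at sites $w$ and $w'$. The yellow arms separate the two blue arms in
$H_\rho\setminus H_R$. In particular, $w$ and $w'$ are distinct and non-adjacent.

Recolor $H_{R+1}$ as follows. Put $a$ on $H_k$, make the two paths of Lemma~\ref{route} blue, and make
all other sites yellow. A site of $S_{k+1}$ has at most two neighbors in $S_k$, and if it has two they
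are adjacent. Hence the two paths create no new connections among the sites of $H_k$. It follows that
$z$ and $z'$ are now connected in $H_\rho$ if and only if $u$ and $u'$ are connected in $H_k$. This
remains true when $a$ is replaced by $b$. So the move changes $\pi_\rho$.

The recoloring map is at most $2^{|H_{R+1}|}$-to-one. Therefore $\|m^L_\rho\|\ge c\,\alpha_4(\rho)$,
which forces $v>0$. \qed

\section{Routing Two Paths} \label{approute}

\begin{lemma} \label{route}
For every $k\ge2$ there is $R>k$ with the following property. Let $u,u'\in S_k$ be distinct and
non-adjacent, and let $w,w'\in S_{R+1}$ be distinct and non-adjacent. Then there are two paths, from
$u$ to $w$ and from $u'$ to $w'$, whose other sites lie in $H_R\setminus H_k$. No site of one path is
equal or adjacent to a site of the other, and each path meets $S_{k+1}$ exactly once.
\end{lemma}

\noindent{\bf Proof.}
Label a site of $S_l$ by $(i,s)$ if it lies $s$ steps counterclockwise from the $i$th corner, where
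$0\le s<l$. Two sites of a ring are adjacent only if they are consecutive on it.

From $u$ and $u'$, go straight outward to $S_{10k}$, keeping the labels fixed. Neither of the two arcs
between the paths becomes shorter, so the paths stay non-adjacent. Then walk along $S_{10k}$, away from
each other, until the two ends are at distance at least $10$.

At the outer ring, suppose that $w$ precedes $w'$ counterclockwise on a shortest arc between them. A
site $(i,s)$ of $S_{R+1}$ with $s\ge1$ has two neighbors in $S_R$, at $s-1$ and $s$ steps from the $i$th
corner. A corner has only the corresponding corner as a neighbor in $S_R$. Step from $w$ to its most
clockwise neighbor in $S_R$, and from $w'$ to its most counterclockwise one. The new sites are at least
two steps apart on $S_R$, and neither is adjacent to the starting site of the other path. Walk along
$S_R$, away from each other, until the two ends are at distance at least $10$.

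It remains to join two well-separated sites of $S_{10k}$ to two well-separated sites of $S_R$. There is
only one cyclic order of two points, so either matching can be realized. If $R$ is large enough in terms
of $k$, two parallel spirals in the annulus between these rings do so without becoming adjacent. \qed

\begin{thebibliography}{99}

\bibitem{ag} M.~Aizenman and G.~Grimmett, Strict monotonicity for critical points in percolation and
ferromagnetic models, {\it J. Stat. Phys.} {\bf 63} (1991).

\bibitem{bn} V.~Beffara and P.~Nolin, On monochromatic arm exponents for 2D critical percolation,
{\it Ann. Probab.} {\bf 39} (2011).

\bibitem{bks} I.~Benjamini, G.~Kalai and O.~Schramm, Noise sensitivity of Boolean functions and
applications to percolation, {\it Publ. Math. IH\'ES} {\bf 90} (1999).

\bibitem{bgs} E.~Broman, C.~Garban and J.~Steif, Exclusion sensitivity of Boolean functions,
{\it Probab. Theory Related Fields} {\bf 155} (2013).

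\bibitem{cai} G.~Cai, Monochromatic arm exponents for critical planar percolation, arXiv:2611.05101.

\bibitem{cfn} F.~Camia, L.~R.~Fontes and C.~M.~Newman, Two-dimensional scaling limits via marked
nonsimple loops, {\it Bull. Braz. Math. Soc.} {\bf 37} (2006).

\bibitem{cn} F.~Camia and C.~M.~Newman, Two-dimensional critical percolation: the full scaling limit,
{\it Comm. Math. Phys.} {\bf 268} (2006); see also arXiv:math/0504036.

\bibitem{dmmy} I.~Dankovi\'c, M.~Markering, J.~Miller and Y.~Yuan, The scaling limit of random walk and
the intrinsic metric on planar critical percolation, arXiv:2604.14122.

\bibitem{gps10} C.~Garban, G.~Pete and O.~Schramm, The Fourier spectrum of critical percolation,
{\it Acta Math.} {\bf 205} (2010).

\bibitem{gps13} C.~Garban, G.~Pete and O.~Schramm, Pivotal, cluster, and interface measures for critical
planar percolation, {\it J. Amer. Math. Soc.} {\bf 26} (2013).

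\bibitem{gps18} C.~Garban, G.~Pete and O.~Schramm, The scaling limits of near-critical and dynamical
percolation, {\it J. Eur. Math. Soc.} {\bf 20} (2018).

\bibitem{gv} C.~Garban and H.~Vanneuville, Exceptional times for percolation under exclusion dynamics,
{\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 52} (2019).

\bibitem{hps} O.~H\"aggstr\"om, Y.~Peres and J.~Steif, Dynamical percolation,
{\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 33} (1997).

\bibitem{hh} P.~C.~Hohenberg and B.~I.~Halperin, Theory of dynamic critical phenomena,
{\it Rev. Mod. Phys.} {\bf 49} (1977).

\bibitem{hs} N.~Holden and X.~Sun, Convergence of uniform triangulations under the Cardy embedding,
{\it Acta Math.} {\bf 230} (2023).

\bibitem{kesten} H.~Kesten, Scaling relations for 2D-percolation, {\it Comm. Math. Phys.} {\bf 109} (1987).

\bibitem{lqsy} C.~Landim, J.~Quastel, M.~Salmhofer and H.-T.~Yau, Superdiffusivity of asymmetric exclusion
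process in dimensions one and two, {\it Comm. Math. Phys.} {\bf 244} (2004).

\bibitem{lp} G.~Last and M.~Penrose, {\it Lectures on the Poisson Process}, Cambridge University Press, 2018.

\bibitem{lsw} G.~Lawler, O.~Schramm and W.~Werner, One-arm exponent for critical 2D percolation,
{\it Electron. J. Probab.} {\bf 7} (2002).

\bibitem{liggett} T.~Liggett, {\it Interacting Particle Systems}, Springer, 1985.

\bibitem{newman} C.~M.~Newman, Normal fluctuations and the FKG inequalities,
{\it Comm. Math. Phys.} {\bf 74} (1980).

\bibitem{nolin} P.~Nolin, Near-critical percolation in two dimensions,
{\it Electron. J. Probab.} {\bf 13} (2008).

\bibitem{nqsz} P.~Nolin, W.~Qian, X.~Sun and Z.~Zhuang, Backbone exponent for two-dimensional percolation,
arXiv:2309.05050.

\bibitem{openai} OpenAI, Conformal limits of critical square-lattice random-cluster interfaces, preprint
(2026), github.com/openai/math.

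\bibitem{ssm} O.~Schramm and S.~Smirnov, On the scaling limits of planar percolation,
{\it Ann. Probab.} {\bf 39} (2011).

\bibitem{ss} O.~Schramm and J.~Steif, Quantitative noise sensitivity and exceptional times for percolation,
{\it Ann. of Math.} {\bf 171} (2010).

\bibitem{smirnov} S.~Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula,
scaling limits, {\it C. R. Acad. Sci. Paris} {\bf 333} (2001).

\bibitem{sw} S.~Smirnov and W.~Werner, Critical exponents for two-dimensional percolation,
{\it Math. Res. Lett.} {\bf 8} (2001).

\bibitem{tv} V.~Tassion and H.~Vanneuville, Noise sensitivity of percolation via differential inequalities,
{\it Proc. Lond. Math. Soc.} {\bf 126} (2023).

\bibitem{yao} C.-L.~Yao, The loop-ensemble scaling limits of near-critical percolation in the plane,
arXiv:2611.15209.

\end{thebibliography}

\end{document}
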